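\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\bo}{\mathrm{bo}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\MU}{\mathrm{MU}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

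\title[The length of the $\TMF$ resolution]{The length of the $\TMF$ resolution, and finite resolutions of $K(n)$-local spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $E_2$-term of the $2$-primary $\TMF$ resolution of any spectrum vanishes above the $5$-line, and $K(2)$-locally above the $4$-line. To do so we construct, at every height $n$ and every prime, a resolution of the $K(n)$-local sphere of length $n^2$ by higher real $K$-theories.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The periodic part of the $\bo$ resolution is very short. The $E_1$-page of the $\bo$-based Adams spectral sequence is enormous, but Mahowald showed that the $v_1$-periodic classes of its $E_2$-page are confined to the $0$-line and the $1$-line \cite{Mahowald}, \cite{LM}. These two lines reflect the $2$-adic fiber sequence
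\begin{equation}\label{eq:J}
L_{K(1)}S \to \KO \to \KO.
\end{equation}
It matters here that one uses real $K$-theory. In the resolution based on complex $K$-theory, the powers of $\eta$ occupy every line.

At height $2$ the role of $\bo$ is played by $\tmf$, and that of $\KO$ by $\TMF = \tmf[\Delta^{-8}]$, both localized at $2$. For a ring spectrum $A$, let $A^\bullet$ denote the cosimplicial spectrum $A^{\wedge \bullet+1}$, which we also regard as a cochain complex in the homotopy category. The \emph{$A$ resolution} of a spectrum $X$ is the $A$-based Adams spectral sequence, with
$$ {}^{A}E_2^{s,t}(X) = H^s(\pi_t(A^\bullet \wedge X)). $$
We will also consider the $K(2)$-local $\TMF$ resolution, with
$$ {}^{\TMF}\widehat{E}_2^{s,t}(X) = H^s(\pi_t L_{K(2)}(\TMF^\bullet \wedge X)). $$

Work on the $\tmf$ resolution has concentrated on its $E_1$-page \cite{BHHM}, \cite{BOSS}, \cite{BMQ}. Behrens, Bhattacharya, and Culver \cite{BBC} determined the $v_2$-localized Adams $E_2$-terms of the spectra which make up this page, and proposed the $\TMF$ resolution as an application. The number of summands in their answer grows exponentially with $s$, and one wants to know how much survives $d_1$. This is known for the type $2$ spectrum $Z$ with $\tmf \wedge Z \simeq k(2)$ \cite{tmfZ}, for which the torsion of $\pi_*\tmf$ plays no role. In general, the Hopkins--Ravenel theorem \cite[Ch.~8]{Ravenel} gives a horizontal vanishing line of unspecified height on an unspecified page.

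Our first result is the height $2$ analog of Mahowald's theorem.

\begin{thm}[see Theorems~\ref{thm:K2} and \ref{thm:TMF}]\label{thm:introTMF}
At the prime $2$, every spectrum $X$ satisfies
\begin{align*}
{}^{\TMF}E_2^{s,*}(X) & = 0 \quad \text{for } s > 5, \\
{}^{\TMF}\widehat{E}_2^{s,*}(X) & = 0 \quad \text{for } s > 4.
\end{align*}
Both bounds are attained by the sphere.
\end{thm}

It follows that an element of the $2$-primary stable stems which is non-trivial in the $E(2)$-local sphere has filtration at most $5$ in the $\tmf$ resolution (Corollary~\ref{cor:tmf}).

Theorem~\ref{thm:introTMF} rests on a generalization of (\ref{eq:J}) to all heights and all primes. Let $E$ be Morava $E$-theory of height $n$ at a prime $p$, and let $\GG_n = \MS_n \rtimes \mathrm{Gal}(\FF_{p^n}/\FF_p)$ be the extended Morava stabilizer group.

\begin{thm}[see Corollary~\ref{cor:main}]\label{thm:introres}
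For every $n \ge 1$ and every $p$ there are $K(n)$-local cofiber sequences
$$ X^s \to C^s \to X^{s+1}, \qquad 0 \le s \le n^2, $$
with $X^0 = L_{K(n)}S$ and $X^{n^2+1} = 0$, such that
\begin{itemize}
\item each $C^s$ is a retract of a finite wedge of spectra $E^{hF}$, with $F \subset \GG_n$ finite,
\item each sequence splits after $K(n)$-locally smashing with any such $E^{hF}$.
\end{itemize}
The length $n^2$ cannot be reduced.
\end{thm}

Finite resolutions of the $K(n)$-local sphere by the spectra $E^{hF}$ were introduced by Goerss, Henn, Mahowald, and Rezk \cite{GHMR} for $n = 2$ and $p = 3$. Henn \cite{Henn07} treated the cases $(p-1) \nmid n$ and $n = p-1$. The case $n = p = 2$ is the subject of \cite{Beaudry}, \cite{BG}, \cite{Henn19}. Henn also constructed algebraic resolutions for all $n$ at odd primes, and raised the problem of realizing them by spectra \cite{Henn07}. To our knowledge this has remained open in all other cases.

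The second condition in Theorem~\ref{thm:introres} makes $C^\bullet$ an Adams resolution with respect to the higher real $K$-theories. This is the link with the $\TMF$ resolution. It is also what makes the construction possible. If the splittings are carried along as part of the induction, then no Toda brackets have to be computed, and we obtain the following.

\begin{thm*}[see Theorem~\ref{thm:realization}]
Every finite resolution of $\ZZ_p$ by summands of finite sums of modules $\ZZ_p[[\GG_n/F]]$, which splits over each finite subgroup, is realized by a resolution of $L_{K(n)}S$.
\end{thm*}

The delicate point in the passage from the $K(2)$-local statement to the $\TMF$ resolution itself is that a cofiber sequence need not induce a long exact sequence of $E_2$-terms. We deal with this by bounding the torsion in the homotopy of the smash powers of $\TMF$. This forces their fracture squares to give short exact sequences of homotopy groups.

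Theorem~\ref{thm:introres} also makes the $K(n)$-local Hopkins--Ravenel vanishing line explicit at the prime $2$ (Corollary~\ref{cor:ANSS}). We do not compute the differentials of the $\TMF$ resolution, and we say nothing about the $v_2$-torsion in the $\tmf$ resolution.

\subsection*{Organization of the paper}

In Section~\ref{sec:perm} we collect some facts about profinite permutation modules.

In Section~\ref{sec:alg} we construct the algebraic resolutions.

In Section~\ref{sec:real} we realize them by spectra, proving Theorem~\ref{thm:introres}.

In Section~\ref{sec:K2} we specialize to the $K(2)$-local and $K(1)$-local $\TMF$ resolutions.

In Section~\ref{sec:torsion} we bound the torsion in $\TMF$-cooperations.

In Section~\ref{sec:TMF} we assemble these results to prove Theorem~\ref{thm:introTMF}.

In Section~\ref{sec:apps} we give applications to the connective $\tmf$ resolution and to the Adams--Novikov spectral sequence.

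\section{Permutation modules}\label{sec:perm}

In this section we prove three lemmas about profinite modules. Throughout, profinite sets and modules are countably based, maps between them are continuous, and $k$ denotes $\ZZ_p$ or $\FF_p$.

\begin{lem}\label{lem:product}
Let $F$ be a finite group and $T$ a profinite $F$-set. Then $T$ is the limit of a tower of finite $F$-sets $T_i$ whose transition maps have equivariant sections. Consequently
$$ k[[T]] \cong k[T_0] \times \prod_i k[T_{i+1} \setminus T_i] $$
is a countable product of modules of the form $k[F/H]$.
\end{lem}

\begin{proof}
Call an $F$-invariant clopen partition of $T$ \emph{good} if each part contains a point fixed by the stabilizer of that part. Equivalently, the projection from $T$ to the set of parts has an equivariant section. It suffices to refine a given invariant partition to a good one. Suppose a part $V$ with stabilizer $H$ has no $H$-fixed point. By compactness, some finite $H$-quotient of $V$ has none. Subdivide $V$ into the fibers of this quotient, and subdivide its translates accordingly. The new parts have smaller stabilizers, so the process terminates.
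\end{proof}

We call a summand of such a module $k[[T]]$ a \emph{$p$-permutation module}. Let $M$ be a module over a profinite group $G$, and let $H \subset G$ be a finite $p$-subgroup. The \emph{Brauer quotient}
$$ M(H) := M^H \Big/ \Big( pM^H + \sum_{K \subsetneq H} \tr_K^H M^K \Big) $$
is a module over the Weyl group $W_H := N_G(H)/H$. This construction is additive and commutes with cofiltered limits, so the formula
\begin{equation}\label{eq:brauer}
k[[T]](H) = \FF_p[[T^H]]
\end{equation}
follows from the case of finite $T$. If $H$ is normal in a finite $p$-subgroup $L$, the double coset formula gives a natural map
\begin{equation}\label{eq:iterated}
M(L) \to M(H)(L/H).
\end{equation}
By (\ref{eq:brauer}), it is an isomorphism when $M$ is a $p$-permutation module over $L$.

\begin{lem}\label{lem:split}
Let $F$ be a finite $p$-group and $f: M' \to M$ a map of $k[F]$-modules, with $M$ a $p$-permutation module. If $f(H)$ is onto for every $H \subset F$, then $f$ is a split epimorphism.
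\end{lem}

\begin{proof}
By induction on $|H|$, the map $M'^H \to M^H$ is onto modulo $p$, hence onto. A map $\prod_i k[F/H_i] \to M$ is the same as a sequence of elements $m_i \in M^{H_i}$ tending to zero. Surjections of profinite groups have continuous pointed sections, so every such map lifts to $M'$. Now apply Lemma~\ref{lem:product}.
\end{proof}

We will use the following properties of a compact $p$-adic analytic group $G$ of dimension $d$ \cite{Lazard}, \cite{DDMS}.
\begin{itemize}
\item Its closed subquotients are analytic of dimension at most $d$, its Sylow $p$-subgroups are open, and $k[[G]]$ is noetherian.
\item It has finitely many conjugacy classes of finite $p$-subgroups.
\item It has arbitrarily small open normal uniform subgroups $U$. These are torsion free, $\FF_p[[U]]$ is local of global dimension $d$, and $H^d(U;\FF_p) \ne 0$.
\end{itemize}
The next lemma is a version of Chouinard's theorem. The proof uses Serre's tensor induction argument \cite{Serre}.

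\begin{lem}\label{lem:chouinard}
Let $G$ be compact $p$-adic analytic, and let $M$ be a finitely generated $\FF_p[[G]]$-module. If $M$ is projective over an open subgroup and over every finite $p$-subgroup, then $M$ is projective.
\end{lem}

\begin{proof}
We may assume that $G$ is pro-$p$, and that $M$ is projective over an open normal uniform subgroup $U$. Tensor induce a finite free resolution of $\FF_p$ from $U$ to $G$. The result is a resolution of $\FF_p$ of finite length, whose terms are summands of modules $\FF_p[[T]]$ with $U$ acting freely on $T$. (For odd $p$, the Koszul signs are absorbed by passing to a double cover of $T$.) In particular the stabilizers $G_t$ are finite.

Let $M^*$ be the Pontryagin dual of $M$. The dual of $H_i(G; \FF_p[[T]] \widehat{\otimes} M)$ is the group $H^i(G; C(T,M^*))$, where $C$ denotes continuous functions. This is a module over $C(T/G,\FF_p)$, and its stalk at the orbit of $t$ is
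$$ H^i(G; C(G/G_t, M^*)) = H^i(G_t; M^*). $$
These stalks vanish for $i > 0$. Tensoring the resolution with $M$, we conclude that $H_i(G;M) = 0$ for large $i$.

Now $H_i(G;M) = H_i(G/U; M_U)$, so $M_U$ is projective over the finite $p$-group $G/U$. Therefore $H_1(G;M) = 0$, and $M$ is projective.
\end{proof}

\section{Algebraic resolutions}\label{sec:alg}

In this section $G$ is a compact $p$-adic analytic group of dimension $d$. Let $\mc{P}$ be the class of summands of finite sums of modules $\ZZ_p[[G/F]]$ with $F$ finite. Following Henn \cite{Henn07}, we call an exact sequence
$$ 0 \to P_\ell \to \cdots \to P_0 \to \ZZ_p \to 0 $$
an \emph{$\mc{F}$-resolution} of length $\ell$ if each $P_s$ lies in $\mc{P}$ and the sequence is split exact over every finite subgroup of $G$. By averaging, neither condition changes if we only allow finite $p$-subgroups.

\begin{thm}\label{thm:alg}
There is an $\mc{F}$-resolution of length $d$.
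\end{thm}

Permutation resolutions of finite length were constructed by Henn \cite{Henn07} for Morava stabilizer groups at odd primes, and by Symonds \cite{Symonds} for profinite groups of finite virtual cohomological dimension. Our use of Brauer quotients follows Symonds. The bound $d$ is the analog of a theorem of Mart\'inez-P\'erez and Nucinkis for discrete groups \cite{MPN}; see \cite{BDP} for its meaning in stable homotopy theory. We give a full proof because we need finite generation, the splittings, and the length simultaneously.

Call a $\ZZ_p[[G]]$-module $M$ \emph{admissible} if, for every finite $p$-subgroup $H$, it is a $p$-permutation module over $H$ and $M(H)$ is finitely generated over $\FF_p[[W_H]]$. The trivial module $\ZZ_p$ is admissible.

The $W_H$-set $(G/F)^H$ has finite stabilizers. It has finitely many orbits, since the orbit of $gF$ is determined by the $F$-conjugacy class of $g^{-1}Hg \subset F$. Thus every $P \in \mc{P}$ is admissible, and $P(H)$ is projective over every open uniform subgroup of $W_H$.

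\begin{lem}\label{lem:top}
Let $M$ be admissible, and let $H$ have maximal order among the finite $p$-subgroups with $M(H) \ne 0$. If $M(H)$ is projective over an open subgroup of $W_H$, then it is a projective $\FF_p[[W_H]]$-module.
\end{lem}

\begin{proof}
Let $K/H$ be a finite $p$-subgroup of $W_H$. By (\ref{eq:brauer}), $M(H)$ is a $p$-permutation $\FF_p[K/H]$-module. By (\ref{eq:iterated}), its Brauer quotients at non-trivial subgroups vanish. Lemma~\ref{lem:split} then shows that every surjection onto it splits, so it is projective over $K/H$. Now apply Lemma~\ref{lem:chouinard}.
\end{proof}

\begin{prop}\label{prop:finite}
There is an $\mc{F}$-resolution of finite length.
\end{prop}

\begin{proof}
Let $M$ be admissible. For one $H$ in each conjugacy class with $M(H) \ne 0$, choose a finitely generated projective $\ZZ_p[[W_H]]$-module $Q_H$ and a map $Q_H \to M^H$ which surjects onto $M(H)$. These give a map
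$$ P := \bigoplus_H \Ind_{N_G(H)}^G Q_H \to M $$
with $P \in \mc{P}$. By (\ref{eq:brauer}), the summand indexed by $H$ has Brauer quotient $Q_H/p$ at $H$, and zero at every subgroup which is not subconjugate to $H$.

The map $P \to M$ is onto on all Brauer quotients. By Lemma~\ref{lem:split} it splits over every finite $p$-subgroup. Its kernel $M'$ therefore fits into exact sequences
$$ 0 \to M'(H) \to P(H) \to M(H) \to 0, $$
and is again admissible.

Starting with $Z_0 = \ZZ_p$ and iterating, we obtain sequences
\begin{equation}\label{eq:syzygy}
0 \to Z_{s+1} \to P_s \to Z_s \to 0.
\end{equation}
Over an open uniform subgroup of $W_H$, the module $Z_s(H)$ is an $s$th syzygy of $\FF_p$. It is thus projective over that subgroup once $s \ge d$.

Suppose $s \ge d$, and let $m$ be the largest order of a subgroup $H$ with $Z_s(H) \ne 0$. By Lemma~\ref{lem:top}, $Z_s(H)$ is projective for each $H$ of order $m$. For these $H$ we choose $Q_H$ so that $Q_H/p \to Z_s(H)$ is an isomorphism. Then $Z_{s+1}(K) = 0$ whenever $|K| \ge m$. After finitely many steps all Brauer quotients vanish, including $Z_s(1) = Z_s/p$, and then $Z_s = 0$.
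\end{proof}

\begin{lem}\label{lem:lift}
Let $P \in \mc{P}$, and suppose $M(H)$ is a projective $\FF_p[[W_H]]$-module. Then the map
$$ \Hom_G(P,M) \to \Hom_{W_H}(P(H), M(H)) $$
is onto.
\end{lem}

\begin{proof}
We may assume that $P = \ZZ_p[[G/F]]$, and that the map to be lifted is supported on a single orbit of $(G/F)^H$. After conjugating $F$, this is the orbit of the identity coset, and $H \subset F$. The map is then determined by an element of $M(H)$ fixed by $N_F(H)/H$. By projectivity, this element is the transfer of the class of some $m \in M^H$.

Consider the $G$-map $P \to M$ which sends the identity coset to $\tr_H^F m$. Let $H' \subset F$ be $G$-conjugate to $H$. By the double coset formula, the class of $\tr_H^F m$ in $M(H')$ is
$$ \sum_{fH \in (F/H)^{H'}} fm. $$
This is zero unless $H'$ is $F$-conjugate to $H$, and for $H' = H$ it is the given element.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
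Take an $\mc{F}$-resolution of length $\ell > d$, with top differential $\partial : P_\ell \to P_{\ell-1}$. Let $H$ have maximal order with $P_\ell(H) \ne 0$. By Lemma~\ref{lem:top}, $P_\ell(H)$ is projective.

The complex $P_\bullet(H)$ is a projective resolution of $\FF_p$ over an open uniform subgroup $U \subset W_H$. Since $\ell > d$, the map $\partial(H)$ is split injective over $U$. The module $P_\ell(H)$ is a summand of a module induced from $U$, and induction from $U$ agrees with coinduction. Hence $\partial(H)$ has a retraction over $W_H$. Lemma~\ref{lem:lift} lifts this retraction to a map $r: P_{\ell-1} \to P_\ell$.

In the profinite ring $\End_G(P_\ell)$, the sequence $(r\partial)^{i!}$ converges to an idempotent $e$. The map $r\partial$ is invertible on $eP_\ell$, and $e(H) = 1$. Therefore $eP_\ell \to \partial(eP_\ell)$ is a contractible summand of the resolution. Discarding it leaves an $\mc{F}$-resolution whose top term $(1-e)P_\ell$ has trivial Brauer quotient at $H$. After finitely many repetitions the top term is zero, and the length has dropped by one.
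\end{proof}

\section{Realizing the resolutions}\label{sec:real}

In this section we show that every $\mc{F}$-resolution comes from topology. All spectra, smash products, and colimits are $K(n)$-local. Fix a closed subgroup $G \subset \GG_n$. We work with modules over the Devinatz--Hopkins spectrum $E^{hG}$, and write
$$ \otimes := \wedge_{E^{hG}}, \qquad E_*X := \pi_*(E \otimes X). $$
For $G = \GG_n$, which has dimension $n^2$, these modules are just $K(n)$-local spectra.

For a finite subgroup $F \subset G$, let $\mc{M}_F$ be the $\infty$-category of $E$-modules with semilinear $F$-action. A profinite $F$-set $T = \lim T_i$ defines an object
$$ E^T := \colim_i \prod_{T_i} E \in \mc{M}_F. $$
For a profinite $\ZZ_p$-module $M$, let $\mc{E}(M)$ be the $E_*$-module of continuous homomorphisms $M \to E_*$, so that
$$ \pi_* E^T = \mc{E}(\ZZ_p[[T]]). $$
We say that a map of $E$-modules \emph{realizes} $\phi$ if it induces $\mc{E}(\phi)$ on homotopy groups. A map of $E^{hG}$-modules realizes $\phi$ if it does so after applying $E \otimes -$.

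We need the following consequences of \cite{DH} and \cite[Thm.~5.4.4]{Rognes}.
\begin{itemize}
\item For a closed subgroup $K \subset G$ there is an equivalence $E \otimes E^{hK} \simeq E^{G/K}$ in $\mc{M}_F$, which is $G$-equivariant on homotopy groups. For open $K$ this is the Galois property, and the general case is a colimit of these.
\item The functor $E \otimes -$ is conservative. Indeed, a continuous section of $\GG_n \to \GG_n/G$ gives a map of $E^{hG}$-algebras $E \to E \wedge E^{hG}$, so $E \otimes X = 0$ implies $E \wedge X = 0$.
\item For finite $F$, the spectrum $E^{hF}$ is the usual homotopy fixed point spectrum. Maps $X \to E^{hF}$ thus correspond to maps $E \otimes X \to E$ in $\mc{M}_F$.
\end{itemize}
Since $K(n)$-local Tate spectra of finite groups vanish \cite{HS}, we also have
\begin{equation}\label{eq:tate}
(E \otimes X)^{hF} \simeq E^{hF} \otimes X.
\end{equation}

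\begin{lem}\label{lem:full}
Every $F$-map $\phi: \ZZ_p[[T']] \to \ZZ_p[[T]]$ is realized by a map $E^T \to E^{T'}$ in $\mc{M}_F$.
\end{lem}

\begin{proof}
The sections in Lemma~\ref{lem:product} decompose $E^T$ as a coproduct of objects $E^{F/H}$, compatibly with the product decomposition of $\ZZ_p[[T]]$. We may therefore assume $T = F/H$. Then $\phi$ is determined by an $H$-invariant function $f: T' \to \ZZ_p$, namely the coefficient of the identity coset.

Since $E^{F/H}$ is induced from $H$, it suffices to lift $f \in \pi_0 E^{T'}$ to $\pi_0 (E^{T'})^{hH}$. The $p$-completion of the ordinary spectrum $\colim_i \prod_{T'_i/H} S$, with trivial $H$-action, maps equivariantly to $E^{T'}$. Its $\pi_0$ is $C(T'/H, \ZZ_p)$, which contains $f$.
\end{proof}

The following notion records what must be carried through the induction.

\begin{defn}
A \emph{model} of a $\ZZ_p[[G]]$-module $M$ is an $E^{hG}$-module $X$, together with a $G$-equivariant isomorphism of $E_*$-modules $E_*X \cong \mc{E}(M)$, satisfying the following condition. For every finite $F \subset G$ there are a profinite $F$-set $T$ and $F$-maps
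$$ M \to \ZZ_p[[T]] \to M $$
with composite the identity, which are realized by maps $E \otimes X \to E^T \to E \otimes X$ in $\mc{M}_F$.
\end{defn}

For example, $E^{hK}$ is a model of $\ZZ_p[[G/K]]$, and $E^{hG}$ is a model of $\ZZ_p$. Lemma~\ref{lem:full} immediately gives the following.

\begin{cor}\label{cor:full}
If $X$ and $X'$ are models of $M$ and $M'$, then every $F$-map $M' \to M$ is realized by a map $E \otimes X \to E \otimes X'$ in $\mc{M}_F$.
\end{cor}

\begin{lem}\label{lem:terms}
Every $P \in \mc{P}$ has a model $C$ such that
\begin{enumerate}
\item $C$ is a retract of a finite wedge of spectra $E^{hF}$, with $F$ a finite $p$-group,
\item if $X$ is a model of $M$, then every $G$-map $P \to M$ is realized by a map $X \to C$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $P = \ZZ_p[[G/F]]$ and $C = E^{hF}$. A $G$-map $\phi: P \to M$ corresponds to an $F$-map $\ZZ_p \to M$. By Corollary~\ref{cor:full}, the latter is realized by a map $E \otimes X \to E$ in $\mc{M}_F$, which is adjoint to a map $X \to E^{hF}$. The induced homomorphism
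$$ \mc{E}(M) \to C(G/F, E_*) $$
is $G$-equivariant, and agrees with $\mc{E}(\phi)$ after evaluation at the identity coset. It therefore equals $\mc{E}(\phi)$.

In general, $P$ is the image of an idempotent on a finite sum of modules $\ZZ_p[[G/F_i]]$, with each $F_i$ a $p$-group. By the first case, this idempotent is realized by a self-map $e$ of $C' = \bigvee_i E^{hF_i}$. Consider the map to the wedge of telescopes
$$ C' \to C'[e^{-1}] \vee C'[(1-e)^{-1}]. $$
The module $E_*C'$ is pro-free, and $e$ is idempotent on it. So this map becomes an equivalence after applying $E \otimes -$ and reducing modulo the maximal ideal of $E_0$. It is thus an equivalence, and we take $C = C'[e^{-1}]$.
\end{proof}

\begin{thm}\label{thm:realization}
Let $P_\bullet$ be an $\mc{F}$-resolution for $G$ of length $\ell$, and let $C^s$ be the model of $P_s$ given by Lemma~\ref{lem:terms}. There are cofiber sequences of $E^{hG}$-modules
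$$ X^s \to C^s \to X^{s+1}, \qquad 0 \le s \le \ell, $$
with $X^0 = E^{hG}$ and $X^{\ell+1} = 0$, such that the complex $E^{hG} \to C^\bullet$ realizes $P_\bullet \to \ZZ_p$. Each sequence splits after applying $E^{hF} \otimes -$, for every finite $F \subset G$.
\end{thm}

\begin{proof}
Break $P_\bullet$ into short exact sequences as in (\ref{eq:syzygy}). Assume inductively that we have a model $X^s$ of $Z_s$. By Lemma~\ref{lem:terms}, the surjection $q: P_s \to Z_s$ is realized by a map $i: X^s \to C^s$. Define $X^{s+1}$ to be the cofiber of $i$.

Let $F \subset G$ be finite, and choose an $F$-equivariant section $\sigma$ of $q$. By Corollary~\ref{cor:full}, it is realized by a map
$$ r: E \otimes C^s \to E \otimes X^s $$
in $\mc{M}_F$. The composite $r \circ (E \otimes i)$ is the identity on homotopy groups, so it is an equivalence in $\mc{M}_F$. Composing $r$ with the inverse of this equivalence, we may assume that $r$ is a retraction of $E \otimes i$. It still realizes $\sigma$.

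Thus the cofiber sequence splits in $\mc{M}_F$ after applying $E \otimes -$. By (\ref{eq:tate}) it splits after applying $E^{hF} \otimes -$. We also get a $G$-equivariant isomorphism
$$ E_*X^{s+1} \cong \mc{E}(P_s)/\mc{E}(Z_s) \cong \mc{E}(Z_{s+1}). $$
The map $C^s \to X^{s+1}$ realizes the inclusion $Z_{s+1} \to P_s$. The section $E \otimes X^{s+1} \to E \otimes C^s$ complementary to $r$ realizes the retraction $1 - \sigma q$ of this inclusion. Since $C^s$ is a model of $P_s$, it follows that $X^{s+1}$ is a model of $Z_{s+1}$.

Finally $Z_{\ell+1} = 0$, so $X^{\ell+1} = 0$.
\end{proof}

We recall some terminology from \cite[Sec.~1]{Miller}. For a ring object $A$, an object is \emph{$A$-injective} if it is a retract of one of the form $A \otimes Y$. An \emph{$A$-resolution} is an augmented complex of $A$-injectives in the homotopy category which becomes exact after mapping into any $A$-injective. The complex $A^{\otimes \bullet+1}$ is an $A$-resolution of the unit. So is any complex of $A$-injectives spliced, starting from the unit, out of cofiber sequences which split after applying $A \otimes -$. As usual, a map lifts to $A$-resolutions uniquely up to chain homotopy.

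\begin{cor}\label{cor:main}
Let $G \subset \GG_n$ be closed of dimension $d$. Then $E^{hG}$ has a resolution $C^\bullet$ as in Theorem~\ref{thm:realization} of length $d$, and none with terms of this form and these splittings is shorter.

Let $A = \prod_i E^{hF_i}$ be a finite product, where the $F_i \subset G$ are finite and every finite $p$-subgroup of $G$ is conjugate into one of them. Then $A^{\otimes \bullet+1}$ is chain homotopy equivalent to $C^\bullet$.
\end{cor}

\begin{proof}
Existence follows from Theorems~\ref{thm:alg} and \ref{thm:realization}. For a finite $p$-subgroup $F$, the spectrum $E^{hF}$ is an $A$-algebra. Hence $C^\bullet$ is an $A$-resolution.

Suppose there is such a resolution of length $\ell$. Applying $E_0$ and reducing modulo the maximal ideal gives a resolution of $\FF_{p^n}$ of length $\ell$ by summands of sums of modules $C(G/F, \FF_{p^n})$. These are acyclic for an open uniform subgroup $U \subset G \cap \MS_n$. Since $H^d(U; \FF_{p^n}) \ne 0$, we have $\ell \ge d$.
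\end{proof}

\section{The $K(2)$-local $\TMF$ resolution}\label{sec:K2}

In this section and the next two we work $2$-locally, and localizations are written explicitly. Put
$$ A := \TMF, \qquad \widehat{A}^\bullet := L_{K(2)}A^\bullet. $$
Take $E$ to be the Morava $E$-theory of the supersingular curve $y^2+y=x^3$ over $\FF_4$. Its automorphism group $G_{24} \subset \MS_2$ has Sylow subgroup $Q_8$, and
$$ L_{K(2)}\tmf \simeq L_{K(2)}A \simeq E^{hG_{48}} $$
for $G_{48} = G_{24} \rtimes \mathrm{Gal}(\FF_4/\FF_2)$ \cite{DFHH}.

\begin{thm}\label{thm:K2}
The complex $\widehat{A}^\bullet \vee \widehat{A}^\bullet$ is chain homotopy equivalent to a complex
$$ C^0 \to C^1 \to C^2 \to C^3 \to C^4 $$
as in Theorem~\ref{thm:realization}, for $G = \MS_2$. Hence any additive functor $\Phi$ from the $K(2)$-local homotopy category to abelian groups satisfies
$$ H^s(\Phi(\widehat{A}^\bullet)) = 0 \quad \text{for } s > 4. $$
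In particular, ${}^{\TMF}\widehat{E}_2^{s,*}(X) = 0$ for $s > 4$ and all $X$.
\end{thm}

\begin{proof}
Every finite $2$-subgroup of $\MS_2$ is isomorphic to a subgroup of $Q_8$. By the Skolem--Noether theorem it is conjugate into $Q_8$ in the division algebra. The uniformizer $1+i$ normalizes $Q_8$, so the conjugating element may be taken in $\MS_2$. Corollary~\ref{cor:main} therefore applies to the $E^{h\MS_2}$-algebra $E^{hG_{24}}$.

We have $E^{hG_{24}} \simeq L_{K(2)}(A \wedge E^{h\MS_2})$, so the resolution based on this algebra is $L_{K(2)}(A^\bullet \wedge E^{h\MS_2})$. The spectrum $E^{h\MS_2}$ is obtained from $L_{K(2)}S$ by adjoining a cube root of unity, and is a wedge of two copies of $L_{K(2)}S$ (see \cite{BG}).
\end{proof}

\begin{rmk}
The terms $C^s$ can be made explicit. Henn's centralizer resolution \cite{Henn19} is an $\mc{F}$-resolution for the kernel $\MS_2^1$ of the reduced norm $\MS_2 \to \ZZ_2^\times/\{\pm 1\} \cong \ZZ_2$. Its terms have models
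$$ D^0 = E^{hG_{24}} \vee E^{hG_{24}}, \quad D^1 = E^{hC_6} \vee E^{hC_4}, \quad D^2 = E^{hC_2}, \quad D^3 = E^{hC_6}. $$
Inducing it to $\MS_2$ gives a resolution of $\ZZ_2[[\ZZ_2]]$. This still splits over finite subgroups, since these lie in $\MS_2^1$ and the center has open image in $\ZZ_2$. For a generator $\gamma$ of $\ZZ_2$, the cone of a lift of $\gamma - 1$ is an $\mc{F}$-resolution for $\MS_2$. We may therefore take $C^s = D^s \vee D^{s-1}$.
\end{rmk}

\begin{prop}\label{prop:K1}
For finite $X$, we have $H^s(\pi_* L_{K(1)}(A^\bullet \wedge X)) = 0$ for $s > 1$.
\end{prop}

\begin{proof}
By work of Hopkins \cite{DFHH} and Laures \cite{Laures}, we have
$$ \pi_* L_{K(1)}A \cong \KO_*[j^{\pm 1}]^\wedge_2, $$
compatibly with the $q$-expansion map $L_{K(1)}A \to \KO((q))^\wedge_2$. The map $\ZZ[j^{\pm 1}]^\wedge_2 \to \ZZ((q))^\wedge_2$ is injective modulo $2$, so it has an additive retraction. Composing $q$-expansion with this retraction identifies $L_{K(1)}A$ with a $K(1)$-local wedge of copies of $\KO$.

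Thus $L_{K(1)}A$ and $\KO^\wedge_2$ define the same class of $K(1)$-local injectives. By Corollary~\ref{cor:main} for $n = 1$, the unit has a $\KO^\wedge_2$-resolution of length $1$.
\end{proof}

We also need some rational information. Beaudry, Goerss, and Henn \cite{BGH} prove that
\begin{equation}\label{eq:BGH}
L_1L_{K(2)}S \simeq L_1(S_2^0 \vee S_2^{-1}) \vee L_0(S_2^{-3} \vee S_2^{-4}) \vee L_1(\Sigma^{-2}S/2 \vee \Sigma^{-3}S/2),
\end{equation}
where $S_2$ is the $2$-complete sphere.

\begin{prop}\label{prop:rational}
The groups $H^s(\pi_t L_{K(1)}\widehat{A}^\bullet)$ are torsion for $s \ge 3$, and
$$ H^4(\pi_0 \widehat{A}^\bullet) \otimes \QQ \cong \QQ_2. $$
\end{prop}

\begin{proof}
Let $L$ be either $L_{K(1)}$ or the identity. The central element $3 \in \GG_2$ gives a ring automorphism of $E^{hG_{48}}$. Acting on every factor, it gives a self-map $\psi$ of $\widehat{A}^\bullet$ lifting the identity of the sphere. So $\psi$ is chain homotopic to the identity.

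By a transfer argument, $\pi_t L\widehat{A}^s$ injects rationally into $\pi_t LL_{K(2)}(E^{\wedge s+1})$. The latter is zero for odd $t$, and for even $t$ the map $\psi$ acts on it by $3^{t/2}$. Hence $H^s(\pi_t L\widehat{A}^\bullet)$ is torsion unless $t = 0$.

Apply $L$ to the finite tower behind Theorem~\ref{thm:K2}. Its spectral sequence collapses rationally, and we find that $H^s(\pi_0 L\widehat{A}^\bullet) \otimes \QQ$ and $\pi_{-s}(LL_{K(2)}S) \otimes \QQ$ have the same dimension over $\QQ_2$. Both claims now follow from (\ref{eq:BGH}), since $L_{K(1)}S$ has rational homotopy only in degrees $0$ and $-1$.
\end{proof}

\section{Torsion in $\TMF$-cooperations}\label{sec:torsion}

In this section we prove the finiteness statement needed to glue the different heights together. We regard $A^s = A^{\wedge s+1}$ as an $A$-module through its first factor. Let
$$ u := c_4^{24}\Delta^{-8} \in \pi_0 A, $$
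an element detected by the modular function $j^8$.

\begin{prop}\label{prop:bounded}
Let $X$ be finite, and let $x$ be either $2$ or $u$. For each $s$ and $t$, the $x$-power torsion in $\pi_t(A^s \wedge X)$ is annihilated by a fixed power of $x$.
\end{prop}

Let $R := \TMF(3)$ and $\Gamma := GL_2(\FF_3)$. The ring $R$ is even, weakly periodic, and Landweber exact. The ring $R_0$ is noetherian, with $R_0^\Gamma = \ZZ_{(2)}[j]$. The generator of the central subgroup $C_2 = \{\pm 1\}$ acts on $R_{2i}$ by $(-1)^i$. Put $B := R^{hC_2}$.

The extension $A \to R$ is faithful and $\Gamma$-Galois \cite{MM}. Consequently, for every spectrum $Y$ there is a homotopy fixed point spectral sequence
$$ E_2(R \wedge Y) = H^*(C_2; R_*Y) \Rightarrow B_*Y $$
with a horizontal vanishing line on a finite page. The same holds for $\Gamma$ in place of $C_2$.

\begin{lem}\label{lem:cycles}
The ring $N := R_0A$ is flat over $R_0$, and $R_*A = R_* \otimes_{R_0} N$. Every element of $N$ is $C_2$-invariant and is a permanent cycle in $E_*(R \wedge A)$. Likewise every element of $R_0$ is a permanent cycle in $E_*(R)$.
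\end{lem}

\begin{proof}
An automorphism of an elliptic curve is determined by its effect on the formal group. Therefore $\Gamma$ acts freely on $\Spec R_0R$ through the second factor. It follows that $R_*A = (R_*R)^\Gamma$, and that $N \to R_0R$ is faithfully flat. Since $R_0R$ is flat over $R_0$, the first sentence follows.

Let $\rho$ be the real regular representation of $C_2$. For a ring spectrum with $C_2$-action, call a class in $\pi_{2i}$ \emph{Real} if it is a permanent cycle in degree $i\rho$ of the $RO(C_2)$-graded homotopy fixed point spectral sequence. The Real classes form a subring.

Hill and Meier \cite{HM} show that $\TMF_1(3)$ has a Real orientation, and that all of its homotopy classes are Real. The ring $R_*$ is \'etale over $\pi_*\TMF_1(3)$. The first non-zero differential on $R_*$ would be a derivation over $\pi_*\TMF_1(3)$, so there is none, and all of $R_*$ is Real.

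Give $R \wedge R$ the diagonal action. We have
$$ R_*R = R_* \otimes_{\MU_*} \MU_*\MU \otimes_{\MU_*} R_*, $$
and all classes of $\MU_*\MU$ are Real for $\MU_{\mathbb{R}} \wedge \MU_{\mathbb{R}}$ \cite{HK}. So all of $R_*R$ is Real. In particular $R_0R$ consists of invariant permanent cycles.

The map $R \wedge A \to R \wedge R$ is equivariant, so $C_2$ acts trivially on $N$. Suppose that the differentials of length less than $r$ vanish on $N$. They are then $N$-linear, and flatness gives
$$ E_r(R \wedge A) \otimes_N R_0R \cong E_r(R \wedge R), $$
where the right side refers to the diagonal action. By faithful flatness, $E_r(R \wedge A)$ injects into $E_r(R \wedge R)$. Hence $d_r$ vanishes on $N$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Write $Z = A^s \wedge X$. We first treat
$$ B \wedge_A Z = B \wedge A^{\wedge s} \wedge X. $$
By Lemma~\ref{lem:cycles}, multiplication gives isomorphisms
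$$ E_r(R \wedge X) \otimes_{R_0} N^{\otimes_{R_0} s} \cong E_r(R \wedge A^{\wedge s} \wedge X) $$
for all $r \ge 2$. Thus $\pi_t(B \wedge_A Z)$ has a finite filtration, each of whose quotients is the tensor product of a finitely generated $R_0$-module with a flat one. Its $x$-power torsion is therefore annihilated by some $x^a$.

Let $I \subset \pi_0A$ be the image of the transfer $\tr: \pi_0B \to \pi_0A$. If $z \in \pi_tZ$ is $x$-power torsion and $b \in \pi_0B$, then
$$ \tr(b)\, x^a z = \tr(b \cdot x^a z) = 0. $$
It remains to show that $2$ and $u$ lie in the radical of $I$.

The map $\pi_0A \to \ZZ_{(2)}[j]$ is integral and has nilpotent kernel. By Lemma~\ref{lem:cycles}, the image of $I$ is the image of the trace from $R_0$ for the group $\Gamma/C_2$. This ideal contains $24$. It also contains a power of $j(j-1728)$, because $\Gamma/C_2$ acts freely on $\Spec R_0$ away from $j = 0, 1728$. Every prime containing it thus contains $2$ and $j$, and the claim follows.
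\end{proof}

\section{The $E_2$-term of the $\TMF$ resolution}\label{sec:TMF}

We can now glue together the rational, $K(1)$-local, and $K(2)$-local resolutions.

\begin{lem}\label{lem:fracture}
Let $Z = A^s \wedge X$ with $X$ finite. The arithmetic and chromatic fracture squares give short exact sequences
\begin{gather}
0 \to \pi_*Z \to \pi_*Z \otimes \QQ \ \oplus \ \pi_*Z^\wedge_2 \to \pi_*Z^\wedge_2 \otimes \QQ \to 0, \label{eq:arith} \\
0 \to \pi_*Z^\wedge_2 \to \pi_*L_{K(1)}Z \oplus \pi_*L_{K(2)}Z \to \pi_*L_{K(1)}L_{K(2)}Z \to 0. \label{eq:chrom}
\end{gather}
\end{lem}

\begin{proof}
Since $Z$ is $E(2)$-local, both squares are pullbacks. We only need to show that the first map in each sequence is injective.

Suppose $z \in \pi_tZ$ is $x$-power torsion and divisible by every power of $x$, where $x$ is $2$ or $u$. Writing $z = x^a z'$, the element $z'$ is also $x$-power torsion. Taking $a$ large, Proposition~\ref{prop:bounded} gives $z = 0$. The case $x = 2$ proves (\ref{eq:arith}).

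Modulo $2$, the function $j$ vanishes exactly on the supersingular locus. Hence
$$ L_{K(1)}(Z/2^m) \simeq (Z/2^m)[u^{-1}], \qquad L_{K(2)}(Z/2^m) \simeq (Z/2^m)^\wedge_u. $$
The case $x = u$, applied to the finite spectrum $X/2^m$, proves (\ref{eq:chrom}) for $Z/2^m$. Since the $2$-torsion in each $\pi_tZ$ is bounded, $\pi_tZ^\wedge_2 = \lim_m (\pi_tZ)/2^m$ injects into $\prod_m \pi_t(Z/2^m)$. This proves (\ref{eq:chrom}) for $Z$.
\end{proof}

\begin{thm}\label{thm:TMF}
For every spectrum $X$, we have ${}^{\TMF}E_2^{s,*}(X) = 0$ for $s > 5$. The groups ${}^{\TMF}\widehat{E}_2^{4,0}(S)$ and ${}^{\TMF}E_2^{5,0}(S)$ are non-zero.
\end{thm}

\begin{proof}
The $E_2$-term commutes with filtered colimits in $X$, so we may assume $X$ is finite. Put $Z^\bullet = A^\bullet \wedge X$, and let
$$ H^s := H^s(\pi_*(Z^\bullet)^\wedge_2). $$
The fracture squares are functorial, so Lemma~\ref{lem:fracture} gives short exact sequences of cochain complexes. From (\ref{eq:chrom}) we get an exact sequence
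$$ H^{s-1}(\pi_*L_{K(1)}L_{K(2)}Z^\bullet) \to H^s \to H^s(\pi_*L_{K(1)}Z^\bullet) \oplus H^s(\pi_*L_{K(2)}Z^\bullet). $$
By Theorem~\ref{thm:K2} and Proposition~\ref{prop:K1}, the right hand term vanishes for $s \ge 5$, and the left hand term vanishes for $s \ge 6$. For $s = 5$ the left hand term is torsion, by Proposition~\ref{prop:rational} and the fact that $X$ is rationally a wedge of spheres. Thus $H^5$ is torsion, and $H^s = 0$ for $s \ge 6$.

The unit of $A$ splits rationally, so $\pi_*Z^\bullet \otimes \QQ$ has no cohomology in positive degrees. For $s \ge 2$, the sequence (\ref{eq:arith}) therefore gives an exact sequence
\begin{equation}\label{eq:final}
H^{s-1} \to H^{s-1} \otimes \QQ \to {}^{\TMF}E_2^{s,*}(X) \to H^s.
\end{equation}
The vanishing for $s \ge 6$ follows.

Now let $X = S$, and work in internal degree $t = 0$. The group $\widehat{H} := {}^{\TMF}\widehat{E}_2^{4,0}(S)$ has $\widehat{H} \otimes \QQ \cong \QQ_2$ by Proposition~\ref{prop:rational}. By the same proposition, Proposition~\ref{prop:K1}, and (\ref{eq:chrom}), the map $H^4 \to \widehat{H}$ is a rational isomorphism.

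The group $\widehat{H}$ is Ext-$2$-complete, being the cohomology of a complex of such groups. Its quotient by a copy of $\ZZ_2$ is then an Ext-$2$-complete torsion group, and so has finite exponent. It follows that $\widehat{H} \to \widehat{H} \otimes \QQ$ is not onto. Neither is $H^4 \to H^4 \otimes \QQ$, and (\ref{eq:final}) gives ${}^{\TMF}E_2^{5,0}(S) \ne 0$.
\end{proof}

\section{Applications to the $\tmf$ and Adams--Novikov resolutions}\label{sec:apps}

In this section $p = 2$. We first return to the connective resolution.

\begin{cor}\label{cor:tmf}
Let $X$ be a spectrum.
\begin{enumerate}
\item An element of $\pi_*X$ of $\tmf$-filtration at least $6$ maps to zero in $\pi_*L_2X$. An element of $\tmf$-filtration at least $5$ maps to zero in $\pi_*L_{K(2)}X$.
\item If $X$ is finite of type $2$, then $v_2^{-1}\,{}^{\tmf}E_2^{s,*}(X) = 0$ for $s > 4$. The kernel of
$$ v_2^{-1}\pi_*X \to \pi_*L_{K(2)}X $$
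consists exactly of the classes represented by elements of $\tmf$-filtration at least $5$.
\end{enumerate}
\end{cor}

\begin{proof}
There is a ring map $\TMF \to E$. By the Hopkins--Ravenel theorem \cite[Ch.~8]{Ravenel}, the $\TMF$-filtration of $\pi_*L_2X$ is therefore finite, and so is its $K(2)$-local analog. The ring map $\tmf \to \TMF$ does not decrease filtration. So (1) follows from Theorems~\ref{thm:K2} and \ref{thm:TMF}.

Telescopic and $K(2)$-localization agree on $\MU$-modules. They also agree on $\tmf$-modules, because the smash product of $\tmf$ with a suitable finite complex of type $0$ is the complex orientable ring $\tmf_1(3)$ \cite{Mathew}. Hence
$$ v_2^{-1}\,{}^{\tmf}E_2(X) \cong {}^{\TMF}\widehat{E}_2(X), $$
which gives the first claim in (2).

For the second, let $Y$ be the cofiber of the map to $X$ from the fifth stage of its $\tmf$-Adams tower. It is finitely built from $\tmf$-modules smashed with $X$, so $v_2^{-1}Y \simeq L_{K(2)}Y$. If $x \in \pi_*X$ is $K(2)$-locally trivial, then some $v_2$-multiple of $x$ vanishes in $\pi_*Y$, and so has filtration at least $5$. The converse is part of (1).
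\end{proof}

Now let $n$ be arbitrary. For a finite subgroup $F \subset \GG_n$, Duan, Li, and Shi \cite{DLS} prove that the Tate spectral sequence for the action of $F$ on $E$ vanishes after page $N_F$, where
$$ N_F = 1, \qquad 2^{n+m} - 2^m + 1, \qquad \text{or} \qquad 2^{n+3} - 7, $$
according as a Sylow $2$-subgroup of $F \cap \MS_n$ is trivial, $C_{2^m}$, or $Q_8$. The second case requires $2^m \le 2n$, and the third requires $n \ge 2$. In all cases $N_F < n2^{n+2}$.

\begin{cor}\label{cor:ANSS}
For every spectrum $X$, the $K(n)$-local $E$-based Adams--Novikov filtration of a non-zero element of $\pi_*L_{K(n)}X$ is less than
$$ (n^2+1)\, n\, 2^{n+2}. $$
\end{cor}

\begin{proof}
Work $K(n)$-locally, and let $J$ be the fiber of $S \to E$. Say that $Y$ has \emph{exponent at most $e$} if
$$ J^{\wedge e} \wedge Y \wedge X \to Y \wedge X $$
is zero on homotopy groups for all $X$. Exponents are subadditive in cofiber sequences, and bounds on them pass to finite wedges and retracts. By Theorem~\ref{thm:introres}, it suffices to show that $E^{hF}$ has exponent at most $N_F + 1$.

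The Tate spectral sequence of $E \wedge X$ is a module over that of $E$, so it also vanishes after page $N_F$. By comparison, the homotopy fixed point spectral sequence for $(E \wedge X)^{hF} = E^{hF} \wedge X$ vanishes from then on in filtrations greater than $N_F$. This is the $E$-based Adams spectral sequence in $E^{hF}$-modules. Finally, the map $J \wedge E^{hF} \to E^{hF}$ factors through the fiber of $E^{hF} \to E$. So the image of $\pi_*(J^{\wedge e} \wedge E^{hF} \wedge X)$ has homotopy fixed point filtration at least $e$, and is zero for $e > N_F$.
\end{proof}

\begin{rmk}
The bound in Corollary~\ref{cor:ANSS} is optimal up to a factor polynomial in $n$, since $\pi_*E^{hC_2}$ has non-zero classes of filtration $2^{n+1}-2$ \cite{HahnShi}.
\end{rmk}

\end{document}
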